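\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\DeclareMathOperator{\Kern}{\mathcal{K}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Sz}{\mathcal{S}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vecY}{\mathbf{Y}}
\newcommand{\Ell}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\fv}{\mathfrak{v}}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Bochner--Riesz means of critical order]{Weak type $(1,1)$ for Bochner--Riesz means of critical order on $2$-step groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a homogeneous sublaplacian on a $2$-step stratified group of topological dimension $d$. We prove that the Bochner--Riesz means of $L$ of order $(d-1)/2$ are of weak type $(1,1)$ on a class of groups containing the Heisenberg, M\'etivier and Heisenberg--Reiter groups and their products. On the free group $N_{3,2}$ the same statement is false. We also show that the order can never be lowered, and that on no stratified group does a Mihlin--H\"ormander condition of order exactly $d/2$ imply weak type $(1,1)$.
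\end{abstract}

\maketitle

\section{Introduction}

A $2$-step stratified group $G$ is the space $\R^{d_1}_x\times\R^{d_2}_y$ with the product
\[(x,y)\cdot(x',y')=(x+x',y+y'+[x,x']/2),\]
where $[\cdot,\cdot]$ is a skew-symmetric bilinear map whose values span $\R^{d_2}\neq\{0\}$. Its topological dimension is $d=d_1+d_2$, and its homogeneous dimension with respect to the dilations $\lambda\cdot(x,y)=(\lambda x,\lambda^2y)$ is $Q=d_1+2d_2$. Each $\mu\in\R^{d_2}$ determines a skew-symmetric form
\[\omega_\mu(x,x')=\langle\mu,[x,x']\rangle=\langle J_\mu x,x'\rangle .\]

Let $X_1,\dots,X_{d_1}$ be the left-invariant vector fields that extend the standard basis of $\R^{d_1}$, and let $L=-\sum_a X_a^2$. Every homogeneous sublaplacian has this form in suitable coordinates. We study the Bochner--Riesz means $(1-tL)_+^\delta$ on $L^1(G)$; by homogeneity one may take $t=1$. For many groups these operators are known to be bounded on $L^1(G)$ when $\delta>(d-1)/2$. Our concern is the critical order $\delta=(d-1)/2$.

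We use two assumptions, neither of which depends on the choice of $L$.
\begin{enumerate}
\item[(A)] There is a decomposition $\R^{d_1}=\fv_1\oplus\dots\oplus\fv_k$, not necessarily orthogonal, such that $[\fv_i,\fv_{i'}]=0$ for $i\ne i'$ and, for each $i$, the nonzero forms among the restrictions $\omega_\mu|_{\fv_i}$ all have the same rank.
\item[(B)] $[x,\R^{d_1}]=\R^{d_2}$ for at least one $x\in\R^{d_1}$.
\end{enumerate}
Both hold with $k=1$ for M\'etivier groups, where $\omega_\mu$ is nondegenerate for all $\mu\neq0$, and so for Heisenberg and Heisenberg-type groups. They also hold with $k=1$ for the Heisenberg--Reiter groups, whose first layer is $\R^{q\times p}\times\R^p$, with $[(U,v),(U',v')]=Uv'-U'v\in\R^q$. They are preserved by direct products, by abelian factors, and by quotients modulo proper subspaces of the second layer.

Denote by $B^s_{2,\infty}$ and $W^s_2$ the usual Besov and Sobolev spaces on $\R$. The following is our main theorem.

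\begin{thm}\label{thm:main}
If $G$ satisfies \textup{(A)} and \textup{(B)}, then $(1-L)_+^{(d-1)/2}$ is of weak type $(1,1)$. More generally, for all $F$ supported in $[1/2,2]$,
\begin{equation}\label{eq:main}
\|F(L)\|_{L^1\to L^{1,\infty}}\le C\|F\|_{B^{d/2}_{2,\infty}}.
\end{equation}
\end{thm}

For the Euclidean Laplacian, weak type $(1,1)$ at the critical order is a theorem of Christ \cite{Ch88}. It was extended to elliptic operators on compact manifolds by Christ and Sogge \cite{CS}; see also \cite{Se91,Tao}. The abstract endpoint theorem of \cite{COSY} is expressed in terms of the doubling dimension, and here it reaches only the order $(Q-1)/2$. As far as we know, the question at the order $(d-1)/2$ had not been decided on any nonabelian stratified group, including the $3$-dimensional Heisenberg group.

Riesz means on Heisenberg groups were studied by Mauceri \cite{Mau} and M\"uller \cite{Mu89}. Boundedness on $L^1$ for $\delta>(d-1)/2$ follows from the kernel estimates behind the multiplier theorems of order $s>d/2$. These are due to Hebisch \cite{He} and M\"uller and Stein \cite{MS} for Heisenberg and related groups, to Martini and M\"uller \cite{MM13} for the free group $N_{3,2}$, and to Martini \cite{Ma15} for Heisenberg--Reiter groups; see also \cite{HZ,Ma12,MM14}. On Heisenberg-type groups the wave estimates of M\"uller and Seeger \cite{MSe} give a multiplier theorem with no $\varepsilon$-loss. It requires integrability of $|t|^{(d-1)/2}\hat F(t)$, which fails logarithmically for the critical Bochner--Riesz multiplier. For recent progress when $p>1$ we refer to \cite{MNSS,Ni1,Ni2}.

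One might expect the endpoint estimate to hold whenever the multiplier theorem of order $s>d/2$ does. This is not the case. The group $N_{3,2}$ of \cite{MM13}, for which $d_1=d_2=3$ and $[x,x']$ is the vector product, satisfies (A) but not (B).

\begin{thm}\label{thm:n32}
On $N_{3,2}$, where $d=6$, the operator $(1-L)_+^{5/2}$ is not of weak type $(1,1)$.
\end{thm}

Thus (B) cannot be dropped from Theorem~\ref{thm:main}. We do not prove that it is necessary for every group satisfying (A). Our last result shows that the order in Theorem~\ref{thm:main} is optimal, and that \eqref{eq:main} has no scale-invariant version.

\begin{thm}\label{thm:necessary}
Let $L$ be a homogeneous sublaplacian on a stratified group of any step and of topological dimension $d\geq2$.
\begin{enumerate}
\item[(i)] The operator $(1-L)_+^\delta$ is not of weak type $(1,1)$ if $0\le\delta<(d-1)/2$, and is not bounded on $L^1$ if $\delta=(d-1)/2$.
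\item[(ii)] Let $\eta\in C_c^\infty(0,\infty)$ be nonzero. There is a function $F$ such that
\[\sup_{t>0}\|\eta\,F(t\cdot)\|_{W_2^{d/2}}<\infty\]
and $F(L)$ is not of weak type $(1,1)$.
\end{enumerate}
\end{thm}

Part (ii) adds the limiting case to the lower bound $s\ge d/2$ of \cite{MM16,MMN}; for limiting cases in Euclidean space see \cite{Se88}. For the Engel group it gives a negative answer to a question left open by Han and Yang \cite{HY}.

\section{Strategy of the proof}\label{s:strategy}

We write $\Kern_T$ for the convolution kernel of a left-invariant operator, so that $Tf=f*\Kern_T$. By Hulanicki's theorem \cite{Hu}, the map $F\mapsto\Kern_{F(L)}$ is continuous from $\Sz(\R)$ to $\Sz(G)$. On $[0,\infty)$, the function $(1-\lambda)_+^{\delta}$ is the sum of a Schwartz function and an element of $B^{\delta+1/2}_{2,\infty}$ supported in $[1/2,2]$. Hence Theorem~\ref{thm:main} reduces to \eqref{eq:main}.

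Fix $F$ as in \eqref{eq:main}, of norm $1$. Multiplying its Littlewood--Paley pieces by a fixed cutoff, we get $F=\sum_{j\ge0}F_j$ with
\begin{equation}\label{eq:Fj}
F_j\in C_c^\infty(1/4,4),\qquad \|F_j^{(n)}\|_2\le C_n\,2^{j(n-d/2)}\quad(n\in\N).
\end{equation}

We decompose further along the spectrum of $\vecY=-i\nabla_y$. We may assume that no $\fv_i$ is abelian, since an abelian summand can be merged with another one. Let $|\mu|_i$ be a Euclidean norm of the form $\omega_\mu|_{\fv_i}$, so that $\max_i|\mu|_i\sim|\mu|$. Fix an even $\chi_0\in C_c^\infty(-2,2)$, equal to $1$ on $[-1,1]$ and nonincreasing on $[0,\infty)$, and put $\chi_1=\chi_0-\chi_0(2\,\cdot)$. For $j\in\N$ and $l\in\Z^k$ with all $l_i\ge-j$, set
\[R=2^j,\qquad M_i=2^{l_i}/R,\qquad \chi_{j,l}(\mu)=\prod_{i:\,l_i=-j}\chi_0(|\mu|_i/M_i)\prod_{i:\,l_i>-j}\chi_1(|\mu|_i/M_i).\]
For other $l$ let $\chi_{j,l}=0$. Then $\sum_l\chi_{j,l}=1$ for each $j$. Define
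\[K_{j,l}=\Kern_{F_j(L)\chi_{j,l}(\vecY)},\qquad |l|=\max_i|l_i|.\]
On the joint spectrum of $L$ and $\vecY$ one has $|\mu|\lesssim\lambda$; see \eqref{eq:laguerre} below. Therefore $K_{j,l}=0$ unless all $M_i\lesssim1$. We assume this from now on, which leaves $O((1+j)^k)$ values of $l$ for each $j$.

Let $|z|\sim|x|+|y|^{1/2}$ be the Carnot--Carath\'eodory norm of $z=(x,y)$. Balls refer to the corresponding left-invariant distance. Implicit constants never depend on $j$ or $l$.

\begin{prp}\label{prp:two}
Assume \textup{(A)} and \textup{(B)}. There is $\varepsilon>0$ such that
\begin{equation}\label{eq:L1}
\|(1+|\cdot|/R)\,K_{j,l}\|_1\lesssim2^{-\varepsilon|l|}.
\end{equation}
Moreover, let $0\le s\le j$ and $r=2^{j-s}$. If $f\in L^1(G)$ satisfies $\int_B|f|\le\kappa r^Q$ for all balls $B$ of radius $r$, then
\begin{equation}\label{eq:L2}
\|f*K_{j,l}\|_2^2\lesssim2^{d_2|l|-s/12}\,\kappa\,\|f\|_1 .
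\end{equation}
\end{prp}

The theorem follows by the method of Fefferman \cite{Fe} and Christ \cite{Ch88}, in which part of the bad function is estimated in $L^2$. Here the orthogonality between different scales comes from the central frequency.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $f\in L^1\cap L^2$, and take a Calder\'on--Zygmund decomposition $f=g+\sum_mb_m$ at height $\kappa$. Thus $\|g\|_2^2\lesssim\kappa\|f\|_1$, each $b_m$ is supported in a ball $B_m$, these balls have bounded overlap, $\|b_m\|_1\lesssim\kappa|B_m|$, and $\sum_m|B_m|\lesssim\|f\|_1/\kappa$. The term $F(L)g$ is controlled in $L^2$.

Let $f_0$ be the sum of the $b_m$ for which $B_m$ has radius at most $1$. For $n\ge1$ let $f_n$ be the sum of those with radius in $(2^{n-1},2^n]$. Then $\sum_n\|f_n\|_1\lesssim\|f\|_1$, and $\int_B|f_n|\lesssim\kappa2^{nQ}$ for all balls $B$ of radius $2^n$. Since $\|K_{j,l}\|_2\lesssim2^{-j(d-1)/2}$, the series
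\[F(L)(f-g)=\sum_{n,j,l}f_n*K_{j,l}\]
converges absolutely in $L^2$.

By \eqref{eq:L1}, the sum of the terms with $j<n$ has $L^1$ norm at most
\[C\sum_n\sum_{j<n}2^{j-n}\|f_n\|_1\lesssim\|f\|_1\]
outside $\bigcup_m2B_m$, which is a set of measure $O(\|f\|_1/\kappa)$. The remaining terms add up to
\[\sum_{l\in\Z^k}\sum_{s\ge0}U_{l,s},\qquad U_{l,s}=\sum_{j\ge s}f_{j-s}*K_{j,l}.\]
Again by \eqref{eq:L1},
\[\sum_l\sum_{s\le24d_2|l|}\|U_{l,s}\|_1\lesssim\sum_l(1+|l|)2^{-\varepsilon|l|}\|f\|_1\lesssim\|f\|_1 .\]
For fixed $l$ the supports of the $\chi_{j,l}$ have bounded overlap, because $|\mu|_1\sim2^{l_1-j}$ on them, except for at most one $j$. Plancherel's theorem in $y$ and \eqref{eq:L2} give
\[\sum_l\sum_{s>24d_2|l|}\|U_{l,s}\|_2\lesssim\sum_l\sum_{s>24d_2|l|}\bigl(2^{d_2|l|-s/12}\kappa\|f\|_1\bigr)^{1/2}\lesssim(\kappa\|f\|_1)^{1/2}.\]
Chebyshev's inequality now yields $|\{|F(L)f|>\kappa\}|\lesssim\|f\|_1/\kappa$.
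\end{proof}

The proof of \eqref{eq:L1} rests on the idea of Martini and M\"uller \cite{MM13}: after truncation to $|\mu|\sim M$, a factor $M|y|$ on the kernel costs only one derivative of the multiplier. This confines the kernel to $|x|\lesssim R$, $|y|\lesssim R/M$, and gives $\|K_{j,l}\|_1\lesssim1$. In \cite{MM13,Ma15} the derivatives in $\mu$ are computed by means of Laguerre identities, which requires the eigenvalues and eigenspaces of $J_\mu$ to vary smoothly. We use instead a linear change of variables that freezes $\omega_\mu$, so that only its rank matters.

The decay in $l$ comes from combining this with a weight in $x$ of the kind used in \cite{He,HZ,Ma12}. Only an arbitrarily small power of that weight is needed, which is why the mild assumption (B) suffices. On $N_{3,2}$ there is no such decay, and the contributions of different values of $M$ accumulate.

\section{The joint functional calculus}

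For a skew-symmetric form $\omega(x,x')=\langle Jx,x'\rangle$, define the twisted convolution
\[a\times b(x)=\int_{\R^{d_1}}a(x')\,b(x-x')\,e^{-i\omega(x',x)/2}\,dx'.\]
With $Z^\pm=\nabla\pm\frac i2Jx$, direct computation gives
\begin{equation}\label{eq:Z}
Z^+(a\times b)=a\times Z^+b,\qquad Z^-(a\times b)=(Z^-a)\times b .
\end{equation}
Note that $2\nabla=Z^++Z^-$ and $iJx=Z^+-Z^-$.

The partial Fourier transform $f\mapsto\int f(\cdot,y)e^{-i\langle\mu,y\rangle}dy$ turns convolution on $G$ into twisted convolution for $\omega_\mu$. It turns $\vecY$ into multiplication by $\mu$, and $L$ into the twisted Laplacian $L_\mu=-\sum_a(Z_a^+)^2$.

Let $\pm ib_1,\dots,\pm ib_n$, with $b_a>0$, be the nonzero eigenvalues of $J_\mu$. Write $x=(x_0,x_1,\dots,x_n)$ according to an orthogonal decomposition of $\R^{d_1}$ into $\ker J_\mu$ and corresponding invariant planes. Let $\Ell_m(u)=L_m(u)e^{-u/2}$, where $L_m$ is the $m$-th Laguerre polynomial of type $0$. If $H$ is a Borel function and $(1+\lambda)^{d_1}H(\lambda)$ is bounded on $[0,\infty)$, then $H(L_\mu)a=a\times V_H(\cdot,\mu)$, where
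\begin{equation}\label{eq:laguerre}
V_H(x,\mu)=\frac{b_1\cdots b_n}{(2\pi)^{d_1-n}}\sum_{m\in\N^n}\int_{\ker J_\mu}H(\Lambda_{m,\xi})\,e^{i\langle\xi,x_0\rangle}\,d\xi\,\prod_{a=1}^n\Ell_{m_a}(b_a|x_a|^2/2)
\end{equation}
and $\Lambda_{m,\xi}=|\xi|^2+\sum_a(2m_a+1)b_a$. This is the Fourier transform on $\ker J_\mu$ combined with the special Hermite expansion in each plane; see \cite{MM14,Th}. Moreover $\|V_H(\cdot,\mu)\|_2^2=V_{|H|^2}(0,\mu)$. The partial Fourier transform of $K_{j,l}$ is $\chi_{j,l}V_{F_j}$.

We need two consequences of the classical estimates for Laguerre functions \cite[Lemmas 1.5.3 and 1.5.4]:
\begin{equation}\label{eq:lagbounds}
|\Ell_m(u)|\lesssim(1+(2m+1)u)^{-1/6}\quad(u\ge0),\qquad\int_0^\infty|\Ell_m(u)|\,du\gtrsim m^{1/2}.
\end{equation}
Note also that, if $\E\subseteq\R^{d_2}$ is an ellipsoid centred at $0$ and $\phi\ge0$, then
\begin{equation}\label{eq:average}
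\int_\E\phi(\mu)\,d\mu\le2^{d_2}\int_\E\int_1^2\phi(t\mu)\,dt\,d\mu .
\end{equation}

\begin{lem}\label{lem:decay}
For each $\mu\neq0$ there is a unit vector $e\in\R^{d_1}$ such that, for all $H$ as above and all $x$,
\begin{equation}\label{eq:decay}
\int_1^2|V_H(x,t\mu)|\,dt\lesssim\int_0^\infty|H(\lambda)|\,(1+\lambda^{1/2}|\langle e,x\rangle|)^{-1/3}\,\lambda^{d_1/2-1}\,d\lambda .
\end{equation}
Moreover, for all ellipsoids $\E$ centred at $0$,
\begin{equation}\label{eq:plancherel}
\int_\E\|V_H(\cdot,\mu)\|_2^2\,d\mu\lesssim|\E|\int_0^\infty|H(\lambda)|^2\lambda^{d_1/2-1}\,d\lambda .
\end{equation}
The constants depend only on $d_1$ and $d_2$.
\end{lem}
\begin{proof}
Set $\phi(u)=(1+u|x_1|^2)^{-1/6}$. Rescaling $\xi$ in \eqref{eq:laguerre} and using \eqref{eq:lagbounds}, we get for $1\le t\le2$
\[|V_H(x,t\mu)|\lesssim b_1\cdots b_n\sum_m\phi((2m_1+1)b_1)\int|H(t\Lambda_{m,\xi})|\,d\xi .\]
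Now $\int_1^2|H(t\Lambda)|\,dt\le2\int_\Lambda^\infty|H(\lambda)|\,d\lambda/\lambda$. Since $\phi$ is nonincreasing,
\[b_1\sum_{m_1:\,(2m_1+1)b_1\le\lambda}\phi((2m_1+1)b_1)\le\int_0^\lambda\phi\lesssim\lambda\,\phi(\lambda).\]
Under the constraint $\Lambda_{m,\xi}\le\lambda$, each further sum, with its factor $b_a$, contributes at most $\lambda$. The integral in $\xi$ contributes $O(\lambda^{d_1/2-n})$. This proves \eqref{eq:decay}, with $e$ any unit vector in the first plane. For \eqref{eq:plancherel}, apply \eqref{eq:decay} to $|H|^2$ at $x=0$ and use \eqref{eq:average}.
\end{proof}

\section{Weighted estimates}

Assume (A), and fix $j$ and $l$. Put $\tilde M_i=\max\{M_i,1/R\}$ and consider the ellipsoids
\[\E=\Bigl\{\mu:\sum_i|\mu|_i^2/M_i^2\le4k\Bigr\},\qquad\tilde\E=\Bigl\{\mu:\sum_i|\mu|_i^2/\tilde M_i^2\le4k\Bigr\}.\]
Then $\supp\chi_{j,l}\subseteq\E\subseteq\tilde\E$. Moreover $\tilde\E$ is uniformly bounded and contains a ball of radius $c/R$ centred at $0$. Our weights are
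\[W(x,y)=1+\frac{|x|}R+\frac1R\sup_{u\in\tilde\E}|\langle u,y\rangle|,\qquad w(x)=\min_{|\mu|=1}|J_\mu x|.\]
In particular $1+|z|/R\lesssim W(z)$. Let $l^\pm=\max\{0,\pm l_1,\dots,\pm l_k\}$.

The next lemma is the only place where the condition on the ranks is used.

\begin{lem}\label{lem:freeze}
Let $\mu\in\supp\chi_{j,l}$ and $u\in\tilde\E$. There are a skew-symmetric form $\omega'$ of norm $O(1/R)$ and a smooth curve $T_\tau\in GL(d_1,\R)$, $|\tau|\le c$, such that $T_0=I$ and
\[\omega_{\mu+\tau u}(T_\tau x,T_\tau x')=\omega_\mu(x,x')+\tau\,\omega'(x,x').\]
The number $c>0$, and the bounds for the derivatives of each order of $T_\tau^{\pm1}$, are independent of $j,l,\mu,u$.
\end{lem}
\begin{proof}
All the forms $\omega_\nu$ are block diagonal with respect to the $\fv_i$, so we may work in one block. If $l_i\le0$, then $|u|_i\lesssim1/R$, and we take $T_\tau=I$ and $\omega'=\omega_u$ on $\fv_i$.

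If $l_i>0$, we take $\omega'=0$ on $\fv_i$. The affine curve $\theta_\tau=M_i^{-1}\omega_{\mu+\tau u}|_{\fv_i}$ has bounded speed. For $|\tau|\le c$ it stays in the compact set
\[\{\omega_\nu|_{\fv_i}:1/4\le|\nu|_i\le4\}.\]
By (A), this set lies in the manifold of forms of a given rank, which is the $GL(\fv_i)$-orbit of a single form $\theta^0$. The orbit map is a submersion. Hence near each point of the orbit there is a smooth $GL(\fv_i)$-valued function $S$ such that $\theta(S(\theta)\cdot,S(\theta)\cdot)=\theta^0$. Finitely many such neighbourhoods, on which $S^{\pm1}$ have bounded derivatives, cover the compact set. If $c$ is small, the curve stays in one of them, and we take $T_\tau=S(\theta_\tau)S(\theta_0)^{-1}$.
\end{proof}

\begin{prp}\label{prp:weighted}
For all integers $N\ge1$,
\[\bigl\|\bigl(W^N+2^{l^+}w/R\bigr)K_{j,l}\bigr\|_2\le C_N\,|\E|^{1/2}R^{-d/2}.\]
\end{prp}
\begin{proof}
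Write $V=V_{F_j}$, and let $\|\cdot\|_*$ be the norm of $L^2(\R^{d_1}\times\supp\chi_{j,l})$. It is enough to show that
\begin{equation}\label{eq:goal}
\|x^\beta\partial_u^pV\|_*\lesssim R^{|\beta|+p}\,|\E|^{1/2}R^{-d/2},\qquad\bigl\||J_\mu x|\,V\bigr\|_*\lesssim|\E|^{1/2}R^{-d/2}
\end{equation}
for $u\in\tilde\E$ and $|\beta|+p\le N$, where $\partial_u=\langle u,\nabla_\mu\rangle$. Indeed $|\partial_u^p\chi_{j,l}|\lesssim R^p$, because $\tilde M_i/M_i\le R$. So the first estimate, applied to the principal semiaxes $u$ of $\tilde\E$, controls $W^NK_{j,l}$ by Plancherel's theorem. If $l^+>0$, then $|J_\mu x|\gtrsim2^{l^+}w(x)/R$ on $\supp\chi_{j,l}$, and the second estimate controls the other term. If $l^+=0$, then $w/R\lesssim W$.

\emph{Step 1: a Leibniz rule.} Fix $\mu\in\supp\chi_{j,l}$ and $u\in\tilde\E$, and take $T_\tau$ and $\omega'$ from Lemma~\ref{lem:freeze}. To a function $a(x,\nu)$ associate the curve
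\[a_\tau(x)=(\det T_\tau)\,a(T_\tau x,\mu+\tau u).\]
This transforms twisted convolution for $\omega_{\mu+\tau u}$ into twisted convolution for $\omega_\mu+\tau\omega'$, which we denote by $\times$. Multiplication by a coordinate $x_m$ is a derivation of this product, and
\[\partial_\tau(a\times b)=\partial_\tau a\times b+a\times\partial_\tau b-\frac i2\sum_{m,m'}\omega'_{mm'}\,(x_ma)\times(x_{m'}b).\]
Consider the commuting operators $D=(x_1,\dots,x_{d_1},\partial_\tau)$. For $\alpha\in\N^{d_1+1}$ set $[\alpha]=|\alpha|+\alpha_{d_1+1}$. Iteration gives
\begin{equation}\label{eq:leibniz}
D^\alpha(a\times b)=\sum_{\beta,\gamma}c^\alpha_{\beta\gamma}\,D^\beta a\times D^\gamma b,\qquad|c^\alpha_{\beta\gamma}|\lesssim R^{|\alpha|-|\beta|-|\gamma|}.
\end{equation}
In this sum $[\beta]+[\gamma]=[\alpha]$ and $|\beta|,|\gamma|\le|\alpha|\le|\beta|+|\gamma|$. The only term with $\beta=0$ is $a\times D^\alpha b$.

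\emph{Step 2: exponentials.} Let $h$ be the curve associated with the partial Fourier transform of $\Kern_{e^{-L}}$. This kernel is a Schwartz function and $|\mu|,|u|\lesssim1$, so each $D^\beta h$ lies in a fixed bounded subset of $\Sz(\R^{d_1})$.

By \eqref{eq:leibniz}, the curves $a$ such that $D^\alpha a$ is continuous with values in $L^1$ for $[\alpha]\le2N$ form a Banach algebra. Adjoin the Dirac mass as a unit; it is annihilated by $D$. Let $e_t=\exp(ith)$ in this algebra. Write $\|a\|_{\rm op}$ for the norm of $\phi\mapsto\phi\times a$ on $L^2(\R^{d_1})$. Since $h$ acts as a self-adjoint operator, $\|e_t\|_{\rm op}=1$.

Apply $D^\alpha$, with $\alpha\ne0$, to the equation $\partial_te_t=ih\times e_t$. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
D^\alpha e_t=\int_0^te_{t-s}\times A^\alpha_s\,ds,\qquad A_s^\alpha=i\sum_{\beta\neq0,\,\gamma}c^\alpha_{\beta\gamma}\,D^\beta h\times D^\gamma e_s .
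\end{equation}
In the last sum $|\beta|\ge1$ and $[\gamma]\le[\alpha]-1$. Induction on $[\alpha]\le 2N$ therefore shows that
\begin{equation}\label{eq:opnorm}
\|A_s^\alpha\|_{\rm op}\lesssim R^{|\alpha|-1}(1+|s|/R)^{[\alpha]-1},\qquad\|D^\alpha e_t\|_{\rm op}\lesssim R^{|\alpha|}(1+|t|/R)^{[\alpha]}.
\end{equation}

\emph{Step 3: an estimate for fixed $\mu$.} Following the classical functional calculus of Dixmier and Hulanicki (see \cite{Hu}), write
\[F_j(\lambda)=e^{-2\lambda}\Phi(e^{-\lambda}),\qquad\Phi(v)=\int_\R\hat\Phi(t)e^{itv}\,dt .\]
Here $\supp\Phi\subseteq[e^{-4},1]$ and $\|\Phi^{(n)}\|_2\lesssim R^{n-d/2}$, by \eqref{eq:Fj}. Then
\[V_\tau=\int_\R\hat\Phi(t)\;h\times e_t\times h\;dt .\]
By \eqref{eq:opnorm}, we may apply $D^\alpha$ under this $L^2$-valued integral.

We have $V(x,\mu+\tau u)=(\det T_\tau)^{-1}V_\tau(T_\tau^{-1}x)$. So $x^\beta\partial_u^pV(\cdot,\mu)$ is a combination, with bounded coefficients, of the functions $\nabla^\gamma D^\alpha V_\tau|_{\tau=0}$ with $|\gamma|\le p$ and $|\alpha|\le|\beta|+p$. Expand $D^\alpha$ by \eqref{eq:leibniz}, and use \eqref{eq:Z} to move $\nabla^\gamma$ onto the two outer factors. We obtain a bounded number of terms
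\begin{equation}\label{eq:terms}
\int_\R\hat\Phi(t)\;a\times D^\alpha e_t\times b\;dt\,\Big|_{\tau=0},\qquad|\alpha|\le|\beta|+p,
\end{equation}
with $a,b$ in a fixed bounded subset of $\Sz(\R^{d_1})$. By \eqref{eq:Z}, the components of $(J_\mu x)V(\cdot,\mu)$ are sums of such terms with $\alpha=0$.

If $\alpha=0$, then \eqref{eq:terms} equals $(\Phi(e^{-L_\mu})a)\times b$. If $\alpha\neq0$, then by \eqref{eq:duhamel} it equals
\[\int_\R\bigl(\Phi_s(e^{-L_\mu})a\bigr)\times A_s^\alpha\times b\;ds,\qquad\Phi_s(v)=\int_s^{(\operatorname{sgn}s)\infty}\hat\Phi(t)\,e^{i(t-s)v}\,dt .\]
For a bounded Borel function $\psi$ on $[0,1]$, put
\[\psi^\sharp(\lambda)=(1+\lambda)^{-d_1}\psi(e^{-\lambda}),\qquad n_\mu(\psi)=\|V_{\psi^\sharp}(\cdot,\mu)\|_2.\]
Young's inequality gives
\[\|\psi(e^{-L_\mu})a\|_2\le\|(1+L_\mu)^{d_1}a\|_1\,n_\mu(\psi)\lesssim n_\mu(\psi).\]
By \eqref{eq:opnorm}, the $L^2$ norm of \eqref{eq:terms} is thus at most a constant times
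\begin{equation}\label{eq:fixedmu}
n_\mu(\Phi)+R^{|\alpha|-1}\int_\R(1+|s|/R)^{2N-1}\,n_\mu(\Phi_s)\,ds .
\end{equation}

\emph{Step 4: integration in $\mu$.} Let $\sigma$ be the image of $(1+\lambda)^{-2d_1}\lambda^{d_1/2-1}d\lambda$ under $\lambda\mapsto e^{-\lambda}$. It is a finite measure on $[0,1]$, and it has bounded density on $I=[e^{-5},1]$ because $d_1\ge2$. By \eqref{eq:plancherel}, the $L^2(\E)$ norm of $\mu\mapsto n_\mu(\psi)$ is $O(|\E|^{1/2}\|\psi\|_{L^2(\sigma)})$. Also $\|\Phi\|_{L^2(\sigma)}\lesssim R^{-d/2}$. In view of \eqref{eq:fixedmu} and Minkowski's inequality, \eqref{eq:goal} will follow from
\begin{equation}\label{eq:last}
\int_\R(1+|s|/R)^{2N-1}\|\Phi_s\|_{L^2(\sigma)}\,ds\lesssim R^{1-d/2}.
\end{equation}

For the part of $\sigma$ on $I$, this is a consequence of
\[\|\Phi_s\|_{L^2(\R)}\lesssim\|\hat\Phi\|_{L^2(|t|\ge|s|)}\lesssim(1+|s|/R)^{-2N-1}R^{-d/2}.\]
For $v\in[0,e^{-5}]$ let $q_v(v')=\Phi(v')/(v'-v)$. Then $\|q_v^{(n)}\|_2\lesssim R^{n-d/2}$ uniformly in $v$. Moreover $\hat\Phi(t)e^{itv}=i\partial_t(\hat q_v(t)e^{itv})$, so $\Phi_s(v)=-i\hat q_v(s)$. By the Cauchy--Schwarz inequality, this part of $\sigma$ contributes to \eqref{eq:last} at most
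\[CR^{1/2}\sup_v\|(1+|\cdot|/R)^{2N}\hat q_v\|_2\lesssim R^{1/2-d/2}.\qedhere\]
\end{proof}

The two estimates of Section~\ref{s:strategy} now follow.

\begin{proof}[Proof of Proposition~\ref{prp:two}]
The map $\mu\mapsto J_\mu x$ is the transpose of $\operatorname{ad}_x=[x,\cdot]$. By (B), the polynomial $P(x)=\det(\operatorname{ad}_x\operatorname{ad}_x^T)$ is not identically zero, and $0\le P(x)\lesssim w(x)^2|x|^{2d_2-2}$. Small negative powers of a nonzero polynomial are locally integrable, so $w^{-2\varepsilon}\in L^1_{\rm loc}$ for some $\varepsilon\in(0,1/2]$.

The function $w$ is homogeneous of degree $1$, and the polar body of $\tilde\E$ has measure $c/|\tilde\E|$. Hence, for $N>d+2$,
\[\int_GW^{2-N}(2^{l^+}w/R)^{-2\varepsilon}\,dx\,dy\lesssim2^{-2\varepsilon l^+}R^d/|\tilde\E| .\]
Since $W^{N/2}(2^{l^+}w/R)^\varepsilon\le W^N+2^{l^+}w/R$, Proposition~\ref{prp:weighted} and the Cauchy--Schwarz inequality give
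\[\|WK_{j,l}\|_1\lesssim2^{-\varepsilon l^+}(|\E|/|\tilde\E|)^{1/2}.\]
Suppose that $l_i<0$. Since $\fv_i$ is not abelian, there is $\mu\in\tilde\E$ with $|\mu|_i\gtrsim1/R$, and $t\mu\in\E$ forces $|t|\lesssim2^{l_i}$. So, in coordinates in which $\tilde\E$ is the unit ball, all semiaxes of $\E$ are at most $1$ and the shortest is $O(2^{l_i})$. Thus $|\E|/|\tilde\E|\lesssim2^{-l^-}$, and \eqref{eq:L1} is proved.

We turn to \eqref{eq:L2}. Let $K^*_{j,l}(z)=\overline{K_{j,l}(z^{-1})}$ and $H=K_{j,l}*K_{j,l}^*$. Then
\[\|f*K_{j,l}\|_2^2\le\|f\|_1\,\sup_z\int_G|f(z')|\,|H(z'^{-1}z)|\,dz'.\]
Averaging the hypothesis on $f$ over the centres of the balls, we see that
\begin{equation}\label{eq:mass}
\int_E|f|\lesssim\kappa\,|E^r|
\end{equation}
for every Borel set $E$, where $E^r$ is its $r$-neighbourhood. Note also that
\[|\E|R^{-d}\lesssim2^{d_2|l|}R^{-Q}.\]
Fix $z=(x,y)$, and let $B$ be the ball of centre $z$ and radius $S=2^{s/(12Q)}R$.

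By Proposition~\ref{prp:weighted} and the Cauchy--Schwarz inequality,
\[|H|\lesssim2^{d_2|l|}R^{-Q}(1+|\cdot|/R)^{-2Q}.\]
Summing \eqref{eq:mass} over dyadic annuli, we find that the integral over $G\setminus B$ is at most $C2^{d_2|l|}\kappa(S/R)^{-Q}=C2^{d_2|l|-s/12}\kappa$.

The partial Fourier transform of $H$ is $\chi_{j,l}^2V_{|F_j|^2}$. By \eqref{eq:average}, \eqref{eq:decay} and \eqref{eq:Fj}, the integral over $B$ is at most a constant times
\[|\E|R^{-d}\sup_{|e|=1}\int_B|f(z')|\,(1+|\langle e,x-x'\rangle|)^{-1/3}\,dz'.\]
Put $A=(rS)^{1/2}$, so that $r\le A\le S$. The part of $B$ where $|\langle e,x-x'\rangle|\le A$ has an $r$-neighbourhood of measure $O(AS^{Q-1})$. By \eqref{eq:mass}, and because $r\ge1$, the last integral is at most
\[C\kappa S^Q(A/S+A^{-1/3})\lesssim\kappa S^Q(r/S)^{1/6}\le\kappa R^Q2^{-s/12}.\]
This proves \eqref{eq:L2}.
\end{proof}

Without (B), the same argument with $\varepsilon=0$ gives $\|K_{j,l}\|_1\lesssim1$. Since there are $O((1+j)^k)$ values of $l$, assumption (A) alone implies that $(1-L)_+^\delta$ is bounded on $L^1$ for $\delta>(d-1)/2$.

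\section{The free group $N_{3,2}$}

We begin with a remark that holds on all stratified groups. The kernel $K$ of $(1-L)_+^\delta$ is bounded and continuous, being the convolution of two $L^2$ kernels. If the operator is of weak type $(1,1)$, then testing it on an approximate identity shows that $K\in L^{1,\infty}$. Consequently
\begin{equation}\label{eq:log}
\int_E|K|\le\int_0^{\|K\|_\infty}\min\{|E|,C/t\}\,dt\lesssim\log(2+|E|)
\end{equation}
for all Borel sets $E$ of finite measure.

\begin{proof}[Proof of Theorem~\ref{thm:n32}]
Suppose that \eqref{eq:log} holds with $\delta=5/2$. Let $\psi=1-\chi_0$ and $0<M<1$, and let $K_M$ be the kernel of $(1-L)_+^{5/2}\psi(|\vecY|/M)$. It is the convolution in $y$ of $K$ with a measure whose total variation does not depend on $M$. So $K_M$ satisfies \eqref{eq:log} uniformly in $M$.

\emph{Step 1: asymptotics of $K_M$.} Fix a unit vector $\theta\in\R^3$ and $y=a\theta+y'$, with $a>0$ and $y'\perp\theta$. In \eqref{eq:laguerre} we now have one plane, $b_1=|\mu|$, and $\ker J_\mu=\R\mu$. For $R\ge1$, use the coordinates
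\[\mu=\pm\rho\,(\gamma\theta+v/R),\qquad\rho>0,\quad v\perp\theta,\quad|v|<R,\quad\gamma=(1-|v|^2/R^2)^{1/2}.\]
Then $d\mu=\rho^2\gamma^{-1}R^{-2}\,d\rho\,dv$. The components of $x=R\theta$ parallel and orthogonal to $\mu$ have lengths $R\gamma$ and $|v|$. The two signs give complex conjugate contributions. Writing $\nu=2m+1$, we get
\[K_M(R\theta,Ry)=\frac{2}{(2\pi)^5R^2}\operatorname{Re}\sum_{m:\,\nu\le1/M}\int_{|v|<R}I_m(R\gamma,v)\,\frac{dv}\gamma,\]
where
\begin{gather*}
I_m(\Lambda,v)=\int_0^\infty\!\!\int_\R e^{i\Lambda(a\rho+\xi)}(1-\nu\rho-\xi^2)_+^{5/2}\,q_{m,v}(\rho)\,d\xi\,d\rho,\\
q_{m,v}(\rho)=\rho^3\,\psi(\rho/M)\,\Ell_m(\rho|v|^2/2)\,e^{i\rho\langle v,y'\rangle}.
\end{gather*}
We extend $q_{m,v}$ by $0$ to $\rho\le0$. For $\rho\le1$, this function and its derivatives decrease rapidly in $v$. In this step the constants may depend on $M$ and $y$.

Substitute $u=1-\nu\rho-\xi^2$ for $\rho$. The phase becomes
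\[\varphi_m-\frac a\nu\Bigl(\xi-\frac\nu{2a}\Bigr)^2-\frac a\nu u,\qquad\varphi_m=\frac a\nu+\frac\nu{4a}.\]
Apply stationary phase in $\xi$, and then the endpoint expansion in $u$, whose leading term comes from
\[\int_0^\infty u^{5/2}e^{-itu}\,du=\Gamma(7/2)\,e^{-7\pi i/4}\,t^{-7/2}.\]
For $\Lambda\geq1/2$ this yields
\[I_m(\Lambda,v)=\sqrt\pi\,\Gamma(7/2)\,\frac{\nu^3}{(a\Lambda)^4}\,q_{m,v}(\rho_m)\,e^{i\Lambda\varphi_m}+O\bigl(\Lambda^{-5}(1+|v|)^{-3}\bigr),\]
where $\rho_m=(1-\nu^2/(4a^2))/\nu$.

The region $|v|\ge R/2$ contributes to $K_M$ a rapidly decreasing function of $R$. In the region $|v|<R/2$ we use dominated convergence, noting that $R\gamma-R\to0$ as $R\to\infty$ for fixed $v$. Laguerre functions are eigenfunctions of the Fourier transform in the plane:
\[\int_{\R^2}\Ell_m(\rho|v|^2/2)\,e^{i\rho\langle v,y'\rangle}\,dv=4\pi(-1)^m\rho^{-1}\Ell_m(2\rho|y'|^2).\]
We conclude that, as $R\to\infty$,
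\begin{equation}\label{eq:asymp}
R^6K_M(R\theta,Ry)=P(R)+o(1),\qquad P(R)=\sum_{m:\,\rho_m>0}\psi(\rho_m/M)\,c_m\cos(R\varphi_m).
\end{equation}
Here $c_m=C(-1)^ma^{-4}\nu^3\rho_m^2\,\Ell_m(2\rho_m|y'|^2)$, with an absolute constant $C>0$.

\emph{Step 2: the mean of $|P|$.} Denote by $\mathbf M$ the mean value of an almost periodic function. Suppose that $a^2$ is irrational. Then the $\varphi_m$ are distinct, and a relation
\[\pm\varphi_{m_1}\pm\varphi_{m_2}\pm\varphi_{m_3}\pm\varphi_{m_4}=0\]
means that the four integers $p_i=\pm(2m_i+1)$ satisfy $\sum p_i=\sum1/p_i=0$. In this case the polynomial $\prod_i(X-p_i)$ is even, so the $p_i$ cancel in pairs. Therefore $\mathbf M(P^4)\le3\,\mathbf M(P^2)^2$. As in the classical argument for lacunary series, H\"older's inequality gives
\begin{equation}\label{eq:mean}
\mathbf M(|P|)\ge6^{-1/2}\Bigl(\sum_{m:\,\rho_m>0}\psi(\rho_m/M)^2c_m^2\Bigr)^{1/2}.
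\end{equation}

\emph{Step 3: conclusion.} Apply \eqref{eq:log} for $K_M$ to the set
\[E=\{(R\theta,Ry):1\le R\le S,\ |\theta|=1,\ |y|\le A\},\]
on which Haar measure is $R^5\,dR\,d\theta\,dy$. We have $\log|E|/\log S\to6$ as $S\to\infty$. On the other hand, by \eqref{eq:asymp}, if $a>0$ then
\[\frac1{\log S}\int_1^S|R^6K_M(R\theta,Ry)|\,\frac{dR}R\longrightarrow\mathbf M(|P|).\]
By Fatou's lemma, the integral of $\mathbf M(|P|)$ over $\{|y|\le A,\ a>0\}$ and over $\theta$ is bounded independently of $A$ and $M$. Use \eqref{eq:mean}, and let $A\to\infty$ and $M\to0$. We obtain
\begin{equation}\label{eq:finite}
\int_0^\infty\int_{\R^2}\Bigl(\sum_{m:\,\rho_m>0}c_m^2\Bigr)^{1/2}dy'\,da<\infty .
\end{equation}

However, for $a\ge8$ the number of indices $m$ with $a/2\le\nu\le a$ is comparable to $a$. For each of them $\rho_m\sim1/a$, and \eqref{eq:lagbounds} gives
\[\int_{\R^2}|c_m|\,dy'\sim a^{-2}\int_0^\infty|\Ell_m(u)|\,du\gtrsim a^{-3/2}.\]
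By Minkowski's inequality, the inner integral in \eqref{eq:finite} is at least $c\,a^{1/2}a^{-3/2}=c/a$. This contradicts \eqref{eq:finite}.
\end{proof}

\section{Necessary conditions}

In this section $G$ is a stratified group of any step, and $p_h=\Kern_{e^{-hL}}$. We use two known facts.

The first is finite propagation speed \cite{Me}: if $\Psi\in\Sz(\R)$ is even and $\supp\hat\Psi\subseteq[-r,r]$, then $\Kern_{\Psi(\sqrt L)}$ is supported in $\{|z|\le r\}$.

The second is that, for all $z$ in a dense open set,
\begin{equation}\label{eq:benarous}
\lim_{h\to0}h^{d/2}e^{|z|^2/(4h)}p_h(z)\in(0,\infty).
\end{equation}
Ben Arous \cite{BA} proved this for the points joined to the identity by a unique minimizing curve which is not abnormal and along which they are not conjugate to the identity. By Agrachev's theorem \cite{Ag}, these points fill a dense open set; see also \cite{BBN}. Let $U$ be the intersection of this set with $\{0<|z|<1\}$.

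The cutoff in the next proof is the one used by Sikora \cite{Si} to obtain upper bounds for heat kernels. We use it in the opposite direction.

\begin{lem}\label{lem:test}
Let $z\in U$. For small $h>0$ there are even functions $\Psi_h\in\Sz(\R)$ such that $\supp\hat\Psi_h\subseteq[-2,2]$,
\[|\Psi_h^{(n)}(\lambda)|\le C_{n,N}(1+h|\lambda|)^{-N}\quad(n,N\in\N),\qquad\Kern_{\Psi_h(\sqrt L)}(z)\ge c\,h^{-(d+1)/2}.\]
The constants may depend on $z$, but not on $h$.
\end{lem}
\begin{proof}
Let $r=|z|$. Take $\vartheta\in C^\infty(\R)$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. For $h<r/4$ set
\[\Psi_h(\lambda)=\frac1h\int_0^\infty\vartheta\Bigl(\frac{t-r}h\Bigr)\chi_0(t)\,e^{(r^2-t^2)/(4h)}\cos(t\lambda)\,dt .\]
The substitution $t=r+hu$ shows that $\Psi_h(\lambda)=\operatorname{Re}(e^{ir\lambda}g_h(h\lambda))$, where the $g_h$ form a bounded family in $\Sz(\R)$. This gives the bounds for the derivatives.

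Without the two cutoffs, the formula would define $\sqrt{\pi/h}\,e^{r^2/(4h)}e^{-h\lambda^2}$. The part removed by $\vartheta$ involves only $t\le r-h$, so its kernel vanishes at $z$. The part removed by $\chi_0$ involves only $t\ge1>r$, so it tends to $0$ in $\Sz(\R)$. Thus
\[\Kern_{\Psi_h(\sqrt L)}(z)=\sqrt{\pi/h}\,e^{r^2/(4h)}p_h(z)+o(1),\]
and \eqref{eq:benarous} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:necessary}]
(i) Let $K$ be the kernel of $(1-L)_+^\delta$, let $z\in U$, and put $H(v)=\Psi_h(\sqrt v)$. Since $\Psi_h$ is even,
\[|H^{(n)}(v)|\lesssim(1+v)^{-n/2}(1+h\sqrt v)^{-N}\qquad(v\ge0).\]
We have $H(v)=c_\delta\int_0^\infty(u-v)_+^\delta H^{(\delta+1)}(u)\,du$, where $H^{(\delta+1)}$ is the Weyl fractional derivative. It is given by Marchaud's formula
\[H^{(\delta+1)}(u)=c\int_0^\infty\Delta_t^nH(u)\,t^{-\delta-2}\,dt,\]
where $\Delta_t$ is the forward difference and $n>\delta+1$. It follows that
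\[|H^{(\delta+1)}(\lambda^2)|\lesssim(1+\lambda)^{-\delta-1}(1+h\lambda)^{-N}.\]
The kernel of $(\lambda^2-L)_+^\delta$ at $z$ is $\lambda^{2\delta+Q}K(\lambda\cdot z)$. So Lemma~\ref{lem:test} gives
\begin{equation}\label{eq:subord}
h^{-(d+1)/2}\lesssim1+\int_1^\infty\lambda^{\delta+1}(1+h\lambda)^{-N}\,\lambda^Q|K(\lambda\cdot z)|\,\frac{d\lambda}\lambda .
\end{equation}

Suppose that the operator is of weak type $(1,1)$, and let $\varepsilon>0$. By \eqref{eq:log}, the function $(1+|\cdot|)^{-\varepsilon}K$ is integrable. In polar coordinates this implies that
\[\int_1^\infty\lambda^{Q-\varepsilon}|K(\lambda\cdot z)|\,\frac{d\lambda}\lambda<\infty\]
for almost all $z$. For such a $z\in U$, the right-hand side of \eqref{eq:subord} is $O(h^{-\delta-1-\varepsilon})$. Hence $\delta\ge(d-1)/2$.

If the operator is bounded on $L^1$, then $K\in L^1$ and we may take $\varepsilon=0$. By dominated convergence the right-hand side of \eqref{eq:subord} is then $o(h^{-\delta-1})$, whence $\delta>(d-1)/2$.

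(ii) Suppose that no such $F$ exists. The condition in (ii) defines a Banach space continuously embedded in $L^\infty$. By the closed graph theorem, which is valid for quasi-Banach spaces, its norm controls $\|F(L)\|_{L^1\to L^{1,\infty}}$. It therefore controls $\|\Kern_{F(L)}\|_{1,\infty}$ for $F\in\Sz(\R)$.

Choose an even $\phi\in\Sz(\R)$ such that $\int\phi(\lambda)e^{-it\lambda}d\lambda$ equals $1$ for $|t|\le2$ and $0$ for $|t|\ge3$. Put
\[\phi_m=\phi(\cdot-m)+\phi(\cdot+m),\qquad k_m=\Kern_{\phi_m(\sqrt L)}.\]
For any choice of signs, all derivatives of $\sum_{m=1}^{m_0}\pm m^{-d/2}\phi_m$ are $O((1+|\lambda|)^{-d/2})$, uniformly in $m_0$ and in the signs. So the functions
\[F(\lambda)=\sum_{m=1}^{m_0}\pm m^{-d/2}\phi_m(\sqrt\lambda)\]
satisfy $\|\eta\,F(t\cdot)\|_{W_2^n}\lesssim(1+t)^{n/2-d/4}$ for all $n\in\N$. By interpolation, they satisfy the condition in (ii) uniformly. Averaging over the signs, we get from the inequalities of Khintchine and Kolmogorov that
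\[\int_U\Bigl(\sum_{m=1}^{m_0}m^{-d}|k_m|^2\Bigr)^{1/4}\lesssim\mathbb E\int_U|\Kern_{F(L)}|^{1/2}\lesssim\mathbb E\,\|\Kern_{F(L)}\|_{1,\infty}^{1/2}\lesssim1 .\]
Hence $\sum_{m\ge1}m^{-d}|k_m(z)|^2<\infty$ for some $z\in U$.

Take the functions $\Psi_h$ of Lemma~\ref{lem:test} for this $z$. By Poisson summation, $\Psi_h=\sum_{m\in\Z}\Psi_h(m)\,\phi(\cdot-m)$, with convergence in $\Sz(\R)$. For every $m_0$, the Cauchy--Schwarz inequality gives
\begin{align*}
h^{-(d+1)/2}&\lesssim\sum_{m\ge0}(1+hm)^{-N}|k_m(z)|\\
&\lesssim\sum_{m\le m_0}|k_m(z)|+h^{-(d+1)/2}\Bigl(\sum_{m>m_0}m^{-d}|k_m(z)|^2\Bigr)^{1/2},
\end{align*}
with constants independent of $h$ and $m_0$. Multiply by $h^{(d+1)/2}$, and let first $h\to0$ and then $m_0\to\infty$. This gives a contradiction.
\end{proof}

\end{document}
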